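# Stable and isoperimetric clusters in weighted cylinders, and a multi-bubble Bakry–Ledoux inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rosales proved that a stable set in the product of a Gaussian line with a weighted manifold having convex boundary and Bakry–Émery curvature at least 1 has totally geodesic boundary. He also showed that horizontal half-spaces are isoperimetric. We extend both results from sets to partitions into any number of cells, and we replace stability by a sharp Morse index bound. The isoperimetric statement follows from a multi-bubble Bakry–Ledoux inequality, which we prove with unequal surface tensions and with all equality cases.

## 1. Setting and results

A weighted manifold is a smooth connected Riemannian manifold $(M^n,g)$, possibly with boundary, with a probability measure $\mu=e^{-W}\mathrm{vol}$, where $W$ is smooth. Put $\mathrm{Ric}_\mu=\mathrm{Ric}+\nabla^2W$ and $\Delta_\mu=\Delta-\langle\nabla W,\nabla\cdot\rangle$. Our hypothesis is:

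**(H)** $M$ is complete, $\partial M$ is empty or locally convex ($\mathrm{II}\ge0$), and $\mathrm{Ric}_\mu\ge g$.

A lower bound $c>0$ reduces to this case by scaling. We write $\mathbb G^k=(\mathbb R^k,\gamma)$ for standard Gauss space. The standard normal density and distribution function are $\varphi$ and $\Phi$, and $\mathcal U=\varphi\circ\Phi^{-1}$.

A **$q$-cluster** $\Omega=(\Omega_1,\dots,\Omega_q)$, $q\ge2$, is a partition of $M$ into sets of positive measure and finite weighted perimeter in the interior of $M$. Null sets are ignored. The interface $\Sigma_{ij}=\partial^*\Omega_i\cap\partial^*\Omega_j$ has unit normal $N_{ij}$ pointing into $\Omega_j$. Let $\sigma$ be $e^{-W}\mathcal H^{n-1}$ restricted to the union of the interfaces, and let $\operatorname{Per}(\Omega)=\sigma(M)$.

More generally, let $C=(c_1,\dots,c_q)$ be affinely independent points of $\mathbb R^{q-1}$. Write $c_{ij}=c_i-c_j$, and similarly for other indexed quantities. Set
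$$\operatorname{Per}_C(\Omega)=\sum_{i<j}|c_{ij}|\,\sigma(\Sigma_{ij}).$$
The regular simplex with unit edges gives $\operatorname{Per}$.

Call a smooth function $\ell$ **linear** if $\nabla^2\ell=0$, $\langle\nabla W,\nabla\ell\rangle=\ell$, and $\nabla\ell$ is tangent to $\partial M$. If $M$ is complete and $|\nabla\ell|=1$, the flow of $\nabla\ell$ splits $M$ as $M_0\times\mathbb G^1$, with coordinate $\ell$. So linear functions are the linear forms on Gaussian factors.

A cluster is **$C$-simplicial** if
$$\Omega_i=\{\ell_i+a_i>\ell_j+a_j\text{ for all }j\ne i\}$$
for constants $a_i$ and linear functions $\ell_i$ with $|\nabla\ell_{ij}|=|c_{ij}|$. When all $|c_{ij}|=1$ we just say **simplicial**. Let $I_C(v)$ be the value of $\operatorname{Per}_C$ on a $C$-simplicial cluster of $\mathbb G^{q-1}$ with cell volumes $v$. It is well defined by Section 3.

### Previous results

Let $B$ satisfy (H).

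* **Stable sets.** The main theorem of Rosales [R, Theorems 3.3 and 4.1] concerns stable sets in $B\times\mathbb G^1$ with finite perimeter and parabolic regular boundary $\Sigma$. It says that $\Sigma$ is connected and
$$\Sigma\text{ is totally geodesic},\qquad \mathrm{Ric}_\mu(N,N)=1\text{ on }\Sigma,\qquad \mathrm{II}(N,N)=0\text{ on }\Sigma\cap\partial M.\tag{F}$$
The parallel field $X$ in his Theorem 3.3 is the gradient of the linear function $\langle\nabla W,X\rangle$, so that setting is also a cylinder. Index estimates for smooth complete hypersurfaces without boundary are known in Gauss space [MR] and in shrinking solitons [AR].
* **Isoperimetric sets.** Rosales shows that horizontal half-spaces minimize, and gives sufficient conditions for uniqueness [R, Corollary 4.4 and Theorem A.1]. The underlying inequality is due to Bakry and Ledoux [BL]. For its equality case see [Mo].
* **Clusters in Gauss space.** For $q\le k+1$, Milman and Neeman [MN1] proved that stable regular clusters in $\mathbb G^k$ are flat and that simplicial clusters are the unique minimizers. Qin [Q, Theorem 5.8] treats three cells with unequal tensions.
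* **Clusters in other spaces.** Using Caffarelli's contraction theorem, Milman and Neeman extended their inequality to Euclidean weights with $\nabla^2W\ge\mathrm{Id}$. They note that their method does not handle these weights directly. The contraction theorem fails on manifolds [DM]. Z. Wang [W] recently proved the multi-bubble conjectures in $\mathbb R^n$ and $\mathbb S^n$.

I know of no extension of either of Rosales's results to three or more cells over a general base $B$.

### New results

The terms *stationary*, *parabolic*, *stable* and *index* are defined in Section 2. The index is computed without volume constraints.

**Theorem A.** Let $B$ satisfy (H), and let $\Omega$ be a stationary parabolic $q$-cluster in $B\times\mathbb G^k$.

1. If $\Omega$ has index at most $k$, then (F) holds on every interface. The bound $k$ is sharp.
2. If $\Omega$ is stable and $q\le k+1$, then (F) holds and every cell is connected. If $q=2$, the regular interface is connected too.
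3. In the situation of (2), either $\Omega$ is simplicial, or it is invariant under translations along a $(k-q+2)$-dimensional subspace of $\mathbb R^k$.

Rosales's theorem is the case $q=2$, $k=1$ of part (2). Even in that case part (3) adds something: every stable set that is not vertical is a half-space $\{\ell>a\}$, and hence a global minimizer.

**Theorem B (multi-bubble Bakry–Ledoux inequality).** Let $M$ satisfy (H). For every $q\ge2$, every $C$, and every $q$-cluster $\Omega$ with volumes $v$,
$$\operatorname{Per}_C(\Omega)\ge I_C(v).$$
Equality holds if and only if $\Omega$ is $C$-simplicial. In that case $M$ splits off $\mathbb G^{q-1}$.

No relation between $q$ and $\dim M$ is assumed. For $q\ge4$ and unequal tensions, the theorem appears to be new even in Gauss space. The proof uses neither the regularity theory of minimizers nor the theorem of [MN1].

**Corollary C.** Let $B$ satisfy (H) and let $q\le k+1$. For all prescribed volumes, the minimizers of $\operatorname{Per}_C$ in $B\times\mathbb G^k$ are exactly the $C$-simplicial clusters. They are all of the form $B\times\Omega'$ if and only if $B$ has no Gaussian factor.

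This is immediate from Theorem B, because $\mathbb G^k$ contains $C$-simplicial clusters of all volumes. Section 5 gives a further consequence, a sharp Lévy–Gromov inequality for partitions into equal volumes.

**Sources of ideas.** Theorem A combines Rosales's translation fields with the summation over inward fields in [MN1]. Lemma 2 is a Gaussian version of Wang's Gram concavity [W, Section 3], and the removal of fluxes by rotations is his idea. Wang compares perimeters along Möbius orbits. Our spaces need not have symmetries, and we use the heat flow instead, through a matrix version of the reverse isoperimetric gradient bound of [BL].

## 2. Stable clusters

### Definitions

A point of $\operatorname{spt}\sigma$ is **regular** if the cluster has one of two forms near it:

* two cells are separated by a smooth hypersurface, transversal to $\partial M$ if the point lies on $\partial M$;
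* the point is interior, and three cells are separated by three smooth sheets meeting at $120^\circ$ along a common smooth boundary, called a junction.

Let $\Sigma$ be the regular set and let $S=\operatorname{spt}\sigma\setminus\Sigma$. In this section, gradients of functions on $\Sigma$ are tangential, and $\|\cdot\|$ is the norm of $L^2(\sigma)$.

The cluster is **parabolic** if $\mathcal H^{n-1}(S)=0$ and there are $\chi_m\in C_c^\infty(M\setminus S)$ with
$$0\le\chi_m\le1,\qquad \|1-\chi_m\|\to0,\qquad\|\nabla\chi_m\|\to0.$$

Let $A=\nabla N$ be the second fundamental form of a sheet. The cluster is **stationary** if its sheets meet $\partial M$ orthogonally and, for some $\lambda\in\mathbb R^q$,
$$\operatorname{tr}A-\langle\nabla W,N_{ij}\rangle=\lambda_{ij}\quad\text{on }\Sigma_{ij}\cap\Sigma.$$

At a junction of cells $i,j,l$, label the ordered pairs $ij,jl,li$ by $r=1,2,3$, modulo 3. Then $\sum N_r=0$, and the outer conormals are $\nu_r=(N_{r+1}-N_{r+2})/\sqrt3$. Put
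$$h_r=A_r(\nu_r,\nu_r),\qquad\kappa_r=(h_{r+1}-h_{r+2})/\sqrt3 .$$
Note that $\sum\kappa_r=0$.

A **field** is a family of functions $f_{ij}=-f_{ji}$ on the sheets, smooth up to their regular boundaries, with $f_1+f_2+f_3=0$ at junctions. For a field with compact support in $\Sigma$, the index form is
$$Q(f)=\int_\Sigma\Big(|\nabla f|^2-\big(|A|^2+\mathrm{Ric}_\mu(N,N)\big)f^2\Big)-\int_{\Sigma\cap\partial M}\mathrm{II}(N,N)f^2-\int_{\text{junctions}}\sum_r\kappa_rf_r^2 .$$
All integrals are weighted. This is the usual second variation of $\operatorname{Per}-\sum\lambda_i\mu(\Omega_i)$; see [CR], [MN2, Theorem 2.31] and [MX, Section 1.2].

The cluster is **stable** if $Q(f)\ge0$ for all such fields with $\sum_j\int_{\Sigma_{ij}}f_{ij}\,d\sigma=0$ for every $i$. Its **index** is the supremum of the dimensions of spaces of compactly supported fields on which $Q$ is negative definite. A stable cluster has index at most $q-1$. The sets in Rosales's theorem are stationary, parabolic and stable in this sense [R, Lemma 2.3].

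Let $R(f)=Q(f)+\|f\|^2$, and use the same letter for the associated bilinear form. For $w\in\mathbb R^k$, let $t_w$ be the field $\langle w,N_{ij}\rangle$.

**Lemma 1.** $R(t_w,f)=0$ for every compactly supported field $f$.

*Proof.* Write $t=t_w$. By [R, Lemma 3.1], on each sheet
$$\Delta_{\Sigma,\mu}t+\big(|A|^2+\mathrm{Ric}_\mu(N,N)\big)t=t,$$
and along $\partial M$ the outer conormal derivative of $t$ is $\mathrm{II}(N,N)t$. After integrating by parts, only the junction term $\sum_rf_r(\partial_{\nu_r}t_r-\kappa_rt_r)$ remains. It suffices to show that the bracket does not depend on $r$.

At a junction the three weighted mean curvatures sum to zero. Since $\sum N_r=0$, so do the terms $\langle\nabla W,N_r\rangle$ and the traces of $A_r$ along the junction. Hence $\sum h_r=0$.

Let $w'$ be the component of $w$ tangent to the junction. Then
$$\partial_{\nu_1}t_1-\kappa_1t_1=\langle\nabla_{w'}N_1,\nu_1\rangle+\frac{h_1(t_2-t_3)-t_1(h_2-h_3)}{\sqrt3}.$$
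The first term is the same for all three sheets, because the frames $(N_r,\nu_r)$ differ by constant rotations. The second is too, because $\sum h_r=\sum t_r=0$ implies
$$h_1t_2-h_2t_1=h_2t_3-h_3t_2=h_3t_1-h_1t_3.\qquad\square$$

### Proof of Theorem A(1)

Suppose (F) fails. We show that the index is at least $k+1$.

For $a\in\mathbb R^q$, define the field $f^a_{ij}=a_i-a_j$. For the standard basis, $\sum_l(f^{e_l}_{ij})^2=2$ on every sheet. Since $\sum\kappa_r=0$, the junction terms cancel in the following sum:
$$\frac12\sum_lR(\chi_mf^{e_l})=\|\nabla\chi_m\|^2-\int_\Sigma\big(|A|^2+\mathrm{Ric}_\mu(N,N)-1\big)\chi_m^2-\int_{\Sigma\cap\partial M}\mathrm{II}(N,N)\chi_m^2 .$$
Both curvature coefficients are nonnegative, and one is positive somewhere. Also $\chi_m\to1$ locally in $H^1$, so the boundary traces converge locally in $L^2$. The sum is therefore negative for large $m$. This gives a compactly supported field $f$ with $R(f)<0$.

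Let $V=\{w:t_w\equiv0\}$.

*Case $V=0$.* Lemma 1, tested with $\chi_m^2t_w$ and with $\chi_mf$, gives
$$R(\chi_mt_w)=\int t_w^2|\nabla\chi_m|^2\to0,\qquad R(\chi_mt_w,f)=\int\langle\nabla\chi_m,\,t_w\nabla f-f\nabla t_w\rangle\to0 .$$
Consequently
$$Q(\chi_mt_w+sf)\longrightarrow s^2R(f)-\|t_w+sf\|^2 .$$
The limit is a negative definite form in $(w,s)\in\mathbb R^{k+1}$. So is the form on the left for large $m$. Hence the index is at least $k+1$.

*General case.* The indicators of the cells have zero derivative along $V$. So $\Omega=\Omega'\times V$, where $\Omega'$ is a stationary cluster in $B\times V^\perp$ that violates (F). Averaging $\chi_m$ over $V$ with the Gaussian measure shows that $\Omega'$ is parabolic.

The previous case applies to $\Omega'$. It gives a space $\mathcal N$ of dimension $k-\dim V+1$ on which $Q'$ is negative definite, and a compactly supported field $f'$ with $R'(f')<0$. Let $y$ be the coordinate on $V$. For $g'\in\mathcal N$ and $b\in V$, Fubini's theorem gives
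$$Q\big(g'+\langle b,y\rangle f'\big)=Q'(g')+|b|^2R'(f').$$
This form is negative definite on a space of dimension $k+1$. It remains so after cutting off far out in $y$.

*Sharpness.* Take $B=\mathbb R$ with weight proportional to $e^{-\beta x^2/2}$, where $1<\beta<2$, and the interface $\{0\}\times\mathbb R^k$. Then (F) fails, and $Q(f)=\int(|\nabla f|^2-\beta f^2)$ has index exactly $k+1$. $\square$

### Proof of Theorem A(2)

The index is at most $q-1\le k$. So (F) holds, and $Q(f)=\|\nabla f\|^2-\|f\|^2$.

Let $\mathcal C$ be the space of bounded fields that are locally constant on each sheet. For $f\in\mathcal C$ we have $Q(\chi_mf)\to-\|f\|^2$. Hence $\dim\mathcal C\le q-1$.

The jumps of a bounded locally constant function on $M\setminus\operatorname{spt}\sigma$ form an element of $\mathcal C$. The set $M\setminus S$ is connected, because $\mathcal H^{n-1}(S)=0$. So the jumps vanish only for constant functions. Therefore $M\setminus\operatorname{spt}\sigma$ has at most $q$ components, and these must be the $q$ cells.

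It follows that $\mathcal C=\{f^a:a\in\mathbb R^q\}$. For $q=2$ this space is one-dimensional, so $\Sigma$ is connected. $\square$

### Proof of Theorem A(3)

Since $A=0$, each $t_w$ lies in $\mathcal C$. So there are $p_1,\dots,p_q\in\mathbb R^k$ such that the $\mathbb R^k$-component of $N_{ij}$ is $p_{ij}$. If the $p_i$ are affinely dependent, then $\dim V\ge k-q+2$ and we are done. Assume they are independent, and write points of the cylinder as $(x,z)$.

*The cells are Lipschitz subgraphs.* Choose $w_i\in\mathbb R^k$ with $\langle w_i,p_{ij}\rangle=1$ for all $j\ne i$. Then $-D_{w_i}1_{\Omega_i}=|D1_{\Omega_i}|$. So $\Omega_i=\{(x,y+sw_i):s<F_i(x,y)\}$ for an extended-real function $F_i$ on $B\times w_i^\perp$.

Integrating $|D_{(x,y)}1_{\Omega_i}|\le-D_{w_i}1_{\Omega_i}$ in $s$ shows that every truncation of $F_i$ is 1-Lipschitz. Since $0<\mu(\Omega_i)<1$, the function $F_i$ is finite and 1-Lipschitz. Thus all slices $\Omega_i^x\subset\mathbb R^k$ are nonempty, and
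$$\Omega_i^x-\operatorname{dist}(x,x')\,w_i\subset\Omega_i^{x'}.\tag{1}$$

*The slices are polyhedra.* The $z$-derivative of $-\sum p_i1_{\Omega_i}$ is $\sum_{i<j}p_{ij}\otimes p_{ij}\,\mathcal H^{n-1}|_{\Sigma_{ij}}$, which is symmetric and nonnegative. For almost every $x$, this map is therefore the gradient of a convex function of $z$ with slopes $-p_1,\dots,-p_q$. Such a function is a maximum of $q$ affine functions. Hence
$$\Omega_i=\{\langle p_{ij},z\rangle+a_{ij}(x)<0\text{ for all }j\ne i\}$$
for some functions $a_i$ on $B$. Since $-a_{ij}(x)=\sup_{\Omega_i^x}\langle p_{ij},\cdot\rangle$, inclusion (1) shows that $a_{ij}$ is Lipschitz.

*The functions $a_{ij}-\lambda_{ij}$ are linear.* Fix $i\ne j$, and put $p=p_{ij}$ and $a=a_{ij}$. The unit normal is proportional to $(\nabla a,p)$ and has second component $p$. So $|\nabla a|^2=1-|p|^2$ almost everywhere.

Let $X$ be a compactly supported vector field with values in $\mathbb R^k$. Apply the divergence theorem on the sheets to $\chi_mX$ and let $m\to\infty$. If the support of $X$ meets only the interface $\Sigma_{ij}$, we get
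$$\int\big(\operatorname{div}_\Sigma X-\langle z,X\rangle\big)\,d\sigma=\lambda_{ij}\int\langle X,N_{ij}\rangle\,d\sigma .$$

Above every point of $B$, the closure of $\Sigma_{ij}$ has a point at positive distance from the other cells. Near that point take $X=\phi(x)\eta(z^\perp)p$, cut off away from the interface. Here $z^\perp$ is the component of $z$ orthogonal to $p$, the functions $\phi$ and $\eta$ have small supports, and $\eta\ge0$ is nonzero. In these coordinates $d\sigma$ is a constant multiple of $e^{-a^2/2|p|^2}d\mu_B\,d\gamma(z^\perp)$. We obtain
$$\int_B\big(-|p|^2\langle\nabla\phi,\nabla a\rangle+\phi a-\lambda_{ij}|p|^2\phi\big)\,e^{-a^2/2|p|^2}\,d\mu_B=0 .$$
This extends to Lipschitz $\phi$. Substituting $\psi=\phi e^{-a^2/2|p|^2}$ and using $|\nabla a|^2=1-|p|^2$ gives
$$\int_B\langle\nabla\psi,\nabla a\rangle\,d\mu_B=\int_B\psi\,(a-\lambda_{ij})\,d\mu_B .$$

So $b=a-\lambda_{ij}$ is a weak, hence smooth, Neumann solution of $\Delta_{\mu_B}b=-b$. Since $|\nabla b|$ is constant, Bochner's formula gives
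$$0=|\nabla^2b|^2+\mathrm{Ric}_{\mu_B}(\nabla b,\nabla b)-|\nabla b|^2 .$$
Hence $\nabla^2b=0$, and $b$ is linear. The functions $\ell_i=-\langle p_i,z\rangle-(a_{i1}-\lambda_{i1})$, with the constants $-\lambda_i$, exhibit $\Omega$ as simplicial. $\square$

## 3. The Gaussian model

Let $E=\{a\in\mathbb R^q:\sum a_i=0\}$. Let $\triangle$ be the probability simplex and $\triangle^\circ$ its relative interior. Translate the $c_i$ so that $\sum c_i=0$, and regard $C$ as the invertible map $\mathbb R^{q-1}\to E$ with rows $c_i$. Put $G=CC^T$, a positive definite operator on $E$, and
$$\Theta(a,C)=\int\max_i\big(a_i+\langle c_i,z\rangle\big)\,d\gamma(z).$$
This is the convolution of $\max$ with the Gaussian of covariance $G$ on $E$. It is smooth and depends on $C$ only through $G$.

Let $K_i$ be the region where the $i$-th function is largest. The common face $F_{ij}$ of $K_i$ and $K_j$ is a translate of a simplicial cone of dimension $q-2$. Denote its Gaussian area by $\alpha_{ij}>0$, and set
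$$\Psi(a)=(\gamma(K_i))_i,\qquad L=\sum_{i<j}\frac{\alpha_{ij}}{|c_{ij}|}\,(e_i-e_j)(e_i-e_j)^T .$$
The operator $L$ is positive definite on $E$, and we take inverses there.

Consider the variation $(a+s\eta,C+sD)$, where $D$ has rows $d_i$. The first derivative of $\Theta$ is $\sum_i\int_{K_i}(\eta_i+\langle d_i,z\rangle)\,d\gamma$. The face $F_{ij}$ moves with normal speed $\phi_{ij}/|c_{ij}|$, where $\phi_{ij}=\eta_{ij}+\langle d_{ij},z\rangle$. So the second derivative at $s=0$ is
$$\sum_{i<j}\frac1{|c_{ij}|}\int_{F_{ij}}\phi_{ij}^2,\tag{2}$$
with Gaussian area measure. In particular $\nabla_a\Theta=\Psi$ and $\nabla_a^2\Theta=L$. The divergence theorem gives $\nabla_C\Theta=\big(\int_{K_i}z\,d\gamma\big)_i=LC$.

For $v\in\triangle^\circ$, the function $\Theta(a,C)-\langle a,v\rangle$ is strictly convex on $E$. It is coercive because $\Theta\ge\max a_i$. Thus $\Psi:E\to\triangle^\circ$ is a diffeomorphism. The minimum is attained at $a=\Psi^{-1}(v)$ and equals $\sum_i\int_{K_i}\langle c_i,z\rangle\,d\gamma$. Therefore
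$$\inf_{a\in E}\big[\Theta(a,C)-\langle a,v\rangle\big]=\operatorname{tr}(C^TLC)=\sum_{i<j}|c_{ij}|\alpha_{ij}=I_C(v),\qquad \nabla^2I_C=-L^{-1}.\tag{3}$$
From now on $L=L(v,C)$ is evaluated at this minimizer.

The infimum in (3) extends $I_C$ upper semicontinuously to $\triangle$. We have
$$I_C(v)\le\sum_i|c_i|\,\mathcal U(v_i)\quad(v\in\triangle^\circ),\qquad I_C\big(se_i+(1-s)e_j\big)\le|c_{ij}|\,\mathcal U(s).\tag{4}$$
The first bound holds because half-spaces maximize the integral of a linear form among sets of given measure. For the second, let $a_l-a_i\to-\infty$ for $l\ne i,j$, which reduces the infimum to the case of two cells.

**Lemma 2.** For fixed $v\in\triangle^\circ$, the function $\mathcal I(G)=I_C(v)$ is strictly concave on the positive definite operators on $E$. Its gradient is $L/2$.

*Proof.* The envelope formula gives $\nabla_CI_C=LC$, so $\nabla\mathcal I=L/2$.

Put $\dot G=DC^T+CD^T$. We differentiate $I_{C+sD}(v)$ twice in two ways: by the chain rule, and by (2) and (3). This gives
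$$\nabla^2\mathcal I(\dot G,\dot G)+\sum_{i<j}\frac{\alpha_{ij}}{|c_{ij}|}|d_{ij}|^2=\min_{\eta\in E}\sum_{i<j}\frac1{|c_{ij}|}\int_{F_{ij}}\phi_{ij}^2 .\tag{5}$$

The minimizing $\eta$ depends linearly on $D$. For this $\eta$, define the fluxes $J_{ij}(D)=|c_{ij}|^{-1}\int_{F_{ij}}\phi_{ij}$. They form an antisymmetric matrix, and minimality says that its row sums vanish. The space $\mathcal Z$ of such matrices has dimension $\binom{q-1}2$.

We claim that
$$D\ne0\ \text{ and }\ J(D)=0\quad\Longrightarrow\quad\nabla^2\mathcal I(\dot G,\dot G)<0.\tag{6}$$
Indeed, each $\phi_{ij}$ then has mean zero on the convex set $F_{ij}$. The Gaussian Poincaré inequality holds on convex sets with constant 1 [BrL], so
$$\int_{F_{ij}}\phi_{ij}^2\le\alpha_{ij}|d_{ij}|^2 .$$
Suppose equality holds. Then $d_{ij}$ is tangent to $F_{ij}$, and $\phi_{ij}$ is extremal for the Poincaré inequality. The Euler–Lagrange equation forces the Neumann condition on every facet of $F_{ij}$. The facet normals of a simplicial cone span its tangent space, so $d_{ij}=0$. Since some $d_{ij}\ne0$, (5) gives (6).

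If $T$ is skew-symmetric on $\mathbb R^{q-1}$, then $D=CT$ has $\dot G=0$. By (6), the map $T\mapsto J(CT)$ is injective. Counting dimensions, it is onto $\mathcal Z$.

Given a symmetric $\dot G\ne0$, choose any $D$ producing it. Add a suitable $CT$ to make $J(D)=0$. This does not change $\dot G$, and (6) finishes the proof. $\square$

Write $\|\cdot\|_1$ for the nuclear norm, the sum of the singular values.

**Lemma 3.** Let $v\in\triangle^\circ$, and let $Z$ be a linear map from a Euclidean space to $E$. Suppose $\|C'^TZ\|_1\le I_{C'}(v)$ for every invertible $C':\mathbb R^{q-1}\to E$. Then
$$\operatorname{tr}(Z^TL^{-1}Z)\le I_C(v).$$
Equality implies $L^{-1}ZZ^TL^{-1}=G$.

*Proof.* By Lemma 2 and (3), the function
$$\delta(G')=\tfrac12I_C(v)+\tfrac12\operatorname{tr}(LG')-\mathcal I(G')$$
is convex, nonnegative, and zero only at $G$.

Let $x=\operatorname{tr}(Z^TL^{-1}Z)$ and $G_\varepsilon=L^{-1}ZZ^TL^{-1}+\varepsilon\,\mathrm{Id}$. Since $Z^TG_0Z=(Z^TL^{-1}Z)^2$, the hypothesis gives
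$$x\le\operatorname{tr}\big((Z^TG_\varepsilon Z)^{1/2}\big)\le\mathcal I(G_\varepsilon)=\tfrac12I_C(v)+\tfrac12x+\tfrac\varepsilon2\operatorname{tr}L-\delta(G_\varepsilon).$$
Letting $\varepsilon\to0$ gives $x\le I_C(v)$.

If equality holds, then $\delta(G_\varepsilon)\to0$. By convexity, $\delta$ is bounded away from zero outside any neighbourhood of $G$. Hence $G_0=G$. $\square$

## 4. Proof of Theorem B

Let $P_t$ be the Neumann heat semigroup of $\Delta_\mu$, and $X_t$ the associated reflecting diffusion. We use the following standard consequences of (H); see [FW, Chapters 2 and 3] and [H].

* **(S1)** $P_t$ is symmetric and conservative, with a smooth positive kernel $p_t$ relative to $\mu$. Moreover $P_tf\to\int f\,d\mu$ in $L^2$ as $t\to\infty$.
* **(S2)** $\|\nabla P_tf\|_\infty\le\|f\|_\infty/\sqrt{2t}$.
* **(S3)** There are random linear maps $\mathsf Q_t:T_xM\to T_{X_t}M$, of operator norm at most $e^{-t}$, such that $dP_tf(x)=\mathbb E_x[df(X_t)\circ\mathsf Q_t]$ for all $f\in C_b^1(M)$.

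For vector-valued $f$, (S3) implies
$$\|dP_tf\|_1\le e^{-t}P_t\|df\|_1.\tag{7}$$

We also use the local short-time behaviour of the heat kernel. At an interior point $o$, locally uniformly in $y,y'\in T_oM$,
$$(2t)^{n/2}e^{-W(o)}\,p_t\big(\exp_o\sqrt{2t}\,y,\ \exp_o\sqrt{2t}\,y'\big)\longrightarrow(2\pi)^{-n/2}e^{-|y-y'|^2/2}\quad(t\to0).\tag{8}$$

### Step 1. A gradient estimate

Let $f:M\to\triangle$ be measurable with mean $v\in\triangle^\circ$. Then $u_t=P_tf$ takes values in $\triangle^\circ$. Put
$$\tau=e^{2t}-1,\qquad\mathcal E_C(u)=\operatorname{tr}\big(du^T\,L(u,C)^{-1}\,du\big).$$
We claim that, for every invertible $C$,
$$\sqrt\tau\,\|C^Tdu_t\|_1\le I_C(u_t).\tag{9}$$

Replacing $f$ by $(1-\varepsilon)f+\varepsilon v$ and then letting $\varepsilon\to0$, we may assume that $f$ takes values in a compact convex subset of $\triangle^\circ$.

By (3), $(\partial_t-\Delta_\mu)I_C(u_t)=\mathcal E_C(u_t)$. By (S2), the right side is bounded for $t$ away from zero. The function $I_C(u_t)$ is bounded and satisfies the Neumann condition. Itô's formula therefore gives, for $0\le s<t$,
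$$\psi(s):=P_s\big[I_C(u_{t-s})\big]=I_C(u_t)-\int_0^sP_r\big[\mathcal E_C(u_{t-r})\big]\,dr.\tag{10}$$

Write $C^Tdu=(C^TL^{1/2})(L^{-1/2}du)$. The matrix Cauchy–Schwarz inequality and (3) give
$$\|C^Tdu\|_1^2\le I_C(u)\,\mathcal E_C(u).$$
Using Cauchy–Schwarz for $P_s$, and then (7), we get
$$-\psi(s)\psi'(s)\ge\big(P_s\|C^Tdu_{t-s}\|_1\big)^2\ge e^{2s}\|C^Tdu_t\|_1^2 .$$
Integrating over $0<s<t$ proves (9).

Since (9) holds for every $C$, Lemma 3 applies at each point with $Z=\sqrt\tau\,du_t$. Hence
$$\mathcal D_t:=\frac{I_C(u_t)}{e^{2t}-1}-\mathcal E_C(u_t)\ge0.\tag{11}$$

### Step 2. Monotonicity

Put $\Lambda(t)=\int I_C(u_t)\,d\mu$. First let $f$ take values in a compact subset of $\triangle^\circ$. Integrating (10) over $M$ gives $\Lambda'=\int\mathcal E_C(u_t)\,d\mu$. Therefore
$$\frac d{dt}\,\frac{\Lambda(t)}{\sqrt{1-e^{-2t}}}=-\frac{\int\mathcal D_t\,d\mu}{\sqrt{1-e^{-2t}}},\qquad\Lambda(\infty)=I_C(v).$$

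From now on let $f=(1_{\Omega_1},\dots,1_{\Omega_q})$. Apply the last identity to $(1-\varepsilon)f+\varepsilon v$, integrate in time, and use Fatou's lemma as $\varepsilon\to0$. We obtain
$$\frac{\Lambda(t)}{\sqrt{1-e^{-2t}}}\ge I_C(v)+\int_t^\infty\frac{\int\mathcal D_s\,d\mu}{\sqrt{1-e^{-2s}}}\,ds.\tag{12}$$

### Step 3. The limit $t\to0$

We show that
$$\limsup_{t\to0}\frac{\Lambda(t)}{\sqrt{2t}}\le\operatorname{Per}_C(\Omega).\tag{13}$$

We first need a dominating function. For $q=2$ and $|c_{12}|=1$, we have $I_C(u)=\mathcal U(u_1)$ and $\mathcal E_C(u)=|\nabla u_1|^2/\mathcal U(u_1)$.

Let $\phi\in C_b^1(M)$ take values in a compact subset of $(0,1)$. By (11), $|\nabla P_s\phi|\le\mathcal U(P_s\phi)/\sqrt{2s}$. Then (10) and (7) give the bound of Bakry and Ledoux:
$$\mathcal U(P_t\phi)-P_t\,\mathcal U(\phi)\le\int_0^t\frac{P_r|\nabla P_{t-r}\phi|}{\sqrt{2(t-r)}}\,dr\le\sqrt{2t}\,P_t|\nabla\phi| .$$

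Choose such functions $\phi_m\to1_{\Omega_i}$ in $L^1(\mu)$, with $\int|\nabla\phi_m|\,d\mu$ tending to the weighted perimeter of $\Omega_i$. The measures $|\nabla\phi_m|\mu$ then converge to $\sigma_i=\sigma|_{\partial^*\Omega_i}$ against bounded continuous functions. Also $\mathcal U(\phi_m)\to0$ in $L^1$. Testing against nonnegative functions in $C_c(M)$, we find
$$\mathcal U(P_t1_{\Omega_i})\le\sqrt{2t}\,P_t\sigma_i\quad\text{a.e.},\qquad\text{where }P_t\sigma_i(x)=\int p_t(x,y)\,d\sigma_i(y).$$

Let $\sigma_C=\sum_{i<j}|c_{ij}|\,\sigma|_{\Sigma_{ij}}$. By the first bound in (4), the functions
$$\rho_t=\frac{I_C(u_t)}{\sqrt{2t}\,P_t\sigma_C}$$
are bounded almost everywhere by a constant depending only on $C$. By symmetry of the kernel,
$$\frac{\Lambda(t)}{\sqrt{2t}}=\int P_t\rho_t\,d\sigma_C.\tag{14}$$

Now blow up at a point $o\in\Sigma_{ij}$, using the coordinates $\exp_o(\sqrt{2t}\,y)$. By De Giorgi's theorem, for $\sigma$-almost every $o$ the cells $\Omega_i$ and $\Omega_j$ converge to complementary half-spaces, say $\{y_1>0\}$ and $\{y_1<0\}$. The rescaled area measure of $\Sigma_{ij}$ converges to that of $\{y_1=0\}$.

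The kernels in (8) and their limit have mass one, so no mass escapes to infinity. Hence, for every $y$,
$$u_t\to\Phi(y_1)e_i+\Phi(-y_1)e_j,\qquad\liminf_{t\to0}\sqrt{2t}\,P_t\sigma_C\ge|c_{ij}|\,\varphi(y_1).$$
Upper semicontinuity and the second bound in (4) give $\limsup I_C(u_t)\le|c_{ij}|\varphi(y_1)$. So $\limsup\rho_t\le1$ at every $y$.

Since $\rho_t$ is uniformly bounded, the reverse Fatou lemma and (8) give $\limsup P_t\rho_t(o)\le1$. A second application, in (14), proves (13).

Combining (12) and (13),
$$\operatorname{Per}_C(\Omega)\ge I_C(v)+\int_0^\infty\frac{\int\mathcal D_t\,d\mu}{\sqrt{1-e^{-2t}}}\,dt\ge I_C(v).\tag{15}$$

### Step 4. Equality

A $C$-simplicial cluster is a product with the Gaussian model, so it gives equality.

Conversely, suppose equality holds. By (15) and continuity, $\mathcal D_t\equiv0$ for all $t>0$. Put $a=\Psi^{-1}(u_t)$, so that $da=L^{-1}du_t$. The equality case of Lemma 3 gives
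$$\tau\,da\,da^T=G.\tag{16}$$

The map $\Psi$ is the convolution of a 0-homogeneous function with the Gaussian of covariance $G$. It is therefore unchanged under $(a,G)\mapsto(sa,s^2G)$. Differentiating at $s=1$ gives
$$\sum_{\alpha,\beta}G_{\alpha\beta}\,\partial_\alpha\partial_\beta\Psi=-La .$$
Together with (16), this turns $\partial_tu=\Delta_\mu u$ into $\partial_ta=\Delta_\mu a-a/\tau$. So $b=\sqrt\tau\,a$ satisfies the Neumann condition and
$$\partial_tb=\Delta_\mu b+b,\qquad\langle\nabla b_i,\nabla b_j\rangle=\langle c_i,c_j\rangle .$$

Bochner's formula now gives
$$0=\tfrac12(\Delta_\mu-\partial_t)|\nabla b_i|^2=|\nabla^2b_i|^2+(\mathrm{Ric}_\mu-g)(\nabla b_i,\nabla b_i).$$
Hence $\nabla b_i$ is parallel and lies in the kernel of the nonnegative form $\mathrm{Ric}_\mu-g$. A parallel field also lies in the kernel of $\mathrm{Ric}$, so $\nabla^2W(\nabla b_i,\cdot)=db_i$.

It follows that $\ell_i=\langle\nabla W,\nabla b_i\rangle$ has gradient $\nabla b_i$ and is linear. Moreover $\partial_tb_i=b_i-\ell_i$ is constant in space. So $\nabla b_i$ and $\ell_i$ do not depend on $t$, and $b=\ell+e^ta^0$ for a constant vector $a^0$. Thus
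$$u_t=\Psi\left(\frac{\ell+e^ta^0}{\sqrt{e^{2t}-1}}\right).$$
Letting $t\to0$ shows that $\Omega_i$ is the set where $\ell_i+a_i^0$ is largest. Since $|\nabla\ell_{ij}|=|c_{ij}|$, the cluster is $C$-simplicial. The gradients $\nabla\ell_{ij}$ span a space of dimension $q-1$, so $M$ splits off $\mathbb G^{q-1}$. $\square$

## 5. A Lévy–Gromov inequality for equal volumes

**Corollary D.** Let $Y^m$, $m\ge2$, be a closed connected manifold with $\mathrm{Ric}\ge m-1$, and let $2\le q\le m+2$. Use normalized volume measures. Every partition of $Y$ into $q$ cells of equal volume has at least the perimeter of the standard partition of $\mathbb S^m$, the one cut out by a centred simplicial cluster of $\mathbb R^{m+1}$. Equality holds only for the standard partition of the unit sphere.

*Proof.* Give $M=(0,\infty)\times Y$ the cone metric $dr^2+r^2g_Y$ and the normalized weight $e^{-r^2/2}$. Then $\mathrm{Ric}_\mu\ge g$. The cone is incomplete, so we check the facts used in Section 4.

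Its completion is an $\mathrm{RCD}(1,\infty)$ space, by [K] and the 1-convexity of $r^2/2$. The radial part of the diffusion is that of the Ornstein–Uhlenbeck process in $\mathbb R^{m+1}$, so it never reaches the vertex. This gives (S1). The gradient bounds of [AGS] give (S2) and $\|\nabla P_tf\|_\infty\le\|\nabla f\|_\infty$. With $\mathsf Q_s$ the damped parallel transport, the local martingale $dP_{t-s}f(X_s)\circ\mathsf Q_s$ is therefore bounded. This gives (S3). The vertex carries no perimeter, and (8) is local. So the argument of Section 4 applies to $M$.

Taking the cone over a partition of $Y$ preserves its volumes. It multiplies the perimeter by
$$\int_0^\infty r^{m-1}e^{-r^2/2}\,dr\Big/\int_0^\infty r^me^{-r^2/2}\,dr,$$
which depends only on $m$. The cone over the standard partition of $\mathbb S^m$ is simplicial, so (15) proves the inequality.

If equality holds, Step 4 shows that the cone over the partition is simplicial. In particular $M$ has a nonzero linear function $\ell$. The equations $r\partial_r\ell=\ell$ and $\nabla^2\ell=0$ give $\ell=r\phi$ with $\nabla_Y^2\phi=-\phi\,g_Y$. By Obata's theorem, $Y=\mathbb S^m$. Finally, a simplicial cluster of $\mathbb R^{m+1}$ that is a cone about the origin is centred. $\square$
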